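\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\aug}{aug}
\DeclareMathOperator{\ev}{ev}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Kt}{\widetilde{K}}

\title[Class numbers in the maximal multiple $\Z_3$-extension]
{On the growth of class numbers in the compositum of all
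$\Z_3$-extensions of a number field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Kt$ be the compositum of all $\Z_p$-extensions of a number
field $K$, and $p^{e_n}$ the $p$-part of the class number of its
$n$-th layer. A conjecture of Greenberg predicts that $e_n$ is a
polynomial in $p^n$ and $n$ for large $n$. In this article, we show
that this prediction for $\Kt/K$ is false when $p=3$. We construct
infinitely many fields $K$ of degree $54$ for which
\[
e_n=2\cdot 3^{7n}-\tfrac{161}{177}\,3^{6n}-\tfrac{16}{177}\,21^n+\nu
\]
for large $n$, where $\nu$ is a constant. The unramified Iwasawa
module of $\Kt$ is pseudo-null in these examples, and we determine
it up to a finite submodule. The fields are non-normal cubic
extensions of a fixed CM field, whose ramified primes are chosen by
the Chebotarev argument from the theory of Euler systems.
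\end{abstract}

\maketitle

\section{Introduction}\label{secintro}

Let $p$ be a prime number, $K$ a number field, and $K_\infty/K$ a
Galois extension whose Galois group $\Gamma$ is isomorphic to
$\Z_p^m$. We denote by $K_n$ the fixed field of $\Gamma^{p^n}$, and
by $p^{e_n}$ the exact power of $p$ dividing the class number of
$K_n$. We put $\Lambda:=\Z_p[[\Gamma]]$. Let $X$ be the Galois group
of the maximal unramified abelian pro-$p$ extension of $K_\infty$,
and $X'$ the quotient of $X$ by the decomposition groups of the
primes above $p$. Both are finitely generated torsion
$\Lambda$-modules.

When $m=1$, Iwasawa's formula gives $e_n=\mu p^n+\lambda n+\nu$ for
large $n$. When $m\ge 2$, Cuoco and Monsky \cite{CM} found the
leading terms of $e_n$, and Monsky \cite{Mo2} refined their result to
\[
e_n=(m_0p^n+l_0n+\alpha^*)\,p^{(m-1)n}+O(np^{(m-2)n})
\]
with $m_0,l_0\in\Z$ and $\alpha^*\in\mathbb{R}$. The following exact
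formula is attributed to Greenberg in \cite{CM} \S 7.

\begin{conj}\label{conj}
There is a polynomial $\Phi\in\Q[T_1,T_2]$, of total degree at most
$m$ and of degree at most one in $T_2$, such that $e_n=\Phi(p^n,n)$
for all sufficiently large $n$.
\end{conj}

Its analogue was proved by Wan \cite{Wan} for function fields, and
by DuBose and Valli\`eres \cite{DV} for graphs. It has long been
understood that module theory alone cannot prove it. For a
$\Lambda$-module killed by $p$, the lengths of the coinvariants form
a Hilbert--Kunz function, and such a function need not be a
polynomial in $p^n$ (\cite{Mo1}, \cite{HM}). The problem is whether
modules of this kind occur in arithmetic.

In this article, we study the canonical case $K_\infty=\Kt$, where
$\Kt$ is the compositum of all $\Z_p$-extensions of $K$. This case
is rigid in several ways. The tower cannot be chosen, and its rank
grows whenever we enlarge a totally imaginary field $K$. No finite
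prime splits completely in $\Kt$, whereas Iwasawa's construction
\cite{Iw} of large $p$-torsion in $X$ rests on such primes. Moreover,
Greenberg's generalized conjecture (\cite{Gre} Conjecture 3.5)
predicts that $X$ is pseudo-null. To our knowledge,
Conjecture~\ref{conj} for $\Kt/K$ has remained open.

In order to state our results, we need some notation. From now on
$p=3$, and we write $\F:=\F_3$. We say that $g\in\F[[y_1,\dots,y_d]]$
has an \emph{isolated critical point} if $g\in(y_1,\dots,y_d)^2$ and
its partial derivatives generate an ideal of finite colength. For
$q=3^n$, we put
\[
s_n(g):=\dim_\F\Bigl(g^{q-1}\cdot
\F[[y_1,\dots,y_d]]/(y_1^q,\dots,y_d^q)\Bigr).
\]
These are the Frobenius splitting numbers of the hypersurface $g=0$.

\begin{thm}\label{thmmain}
Let $r\ge 9$ be a power of $3$, and put $d:=r-2$. Suppose that
$g\in\F[[y_1,\dots,y_d]]$ has an isolated critical point. Then there
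are infinitely many number fields $K$ of degree $6r$ such that the
following hold for $K_\infty=\Kt$.
\begin{enumerate}[{\rm (i)}]
\item We have $X'\simeq\Lambda/I$ for an ideal $I$ such that
$\Lambda/I$ is isomorphic to
$\F[[x,y_1,\dots,y_d]]/(x(x+g))$ as a ring.
\item The kernel of $X\to X'$ is finite. In particular, $X$ is
pseudo-null.
\item There is an integer $\nu\ge0$ such that
$e_n=2\cdot3^{dn}-s_n(g)+\nu$ for all sufficiently large $n$.
\end{enumerate}
\end{thm}

By taking $g=y_1^2+\dots+y_d^2$, we obtain the following.

\begin{cor}\label{cormain}
Let $r$ and $d$ be as above, and put $l:=(2^{d-1}-1)/3$. There are
infinitely many number fields $K$ of degree $6r$ such that for
$\Kt/K$ we have
\[
e_n=2\cdot3^{dn}-3^{(d-1)n}
+2^{d-1}\cdot\frac{3^{(d-1)n}-l^n}{3^{d-1}-l}+\nu
\]
for all sufficiently large $n$. Conjecture~\ref{conj} fails for
$\Kt/K$, even if $n$ is restricted to an arithmetic progression and
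the conditions on the degrees are dropped.
\end{cor}

The case $r=9$ is the formula in the abstract. Since $l$ is unbounded
as $r$ varies, the conjecture cannot be repaired by allowing a fixed
finite list of further exponentials. Note that Greenberg's
generalized conjecture holds for all these fields.

The proof of Theorem~\ref{thmmain} has three steps.
\begin{enumerate}[(I)]
\item We fix a CM field $k$ of degree $2r$, and choose $r+1$ primes
of $k$ whose Frobenius elements induce prescribed linear forms on
units and on Selmer groups. Class field theory gives a cocycle $z$ of
$G_k$, ramified at these primes, with values in the ring $R$
appearing in (i).
\item We choose a non-normal cubic extension $K/k$ which is totally
ramified at the same primes. The cocycle $z$ becomes unramified over
$K$, and gives a surjection $X'\to R$.
\item We prove that this surjection is injective, by showing that $z$
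lifts to no non-trivial extension of $R$ by $\F$.
\end{enumerate}
The step (III) is the main point. The field $K$ has at least $2r$
independent $\Z_3$-extensions which do not come from $k$, and we must
show that the Iwasawa module does not grow in any of these
directions. A lower bound for $X'$ would not be enough, because the
term $l^n$ is of low order.

Several ideas in (I) and (II) are due to others. Absorbing
ramification at primes which are inert in a CM extension is Iwasawa's
idea \cite{Iw}. Ozaki \cite{Oz} used the Chebotarev density theorem
to construct $\Z_p$-extensions with prescribed Iwasawa modules.
Realizing a given linear form on units by an auxiliary prime goes
back to Thaine \cite{Th}, and is a basic step of the Euler system
argument \cite{Ru}. We use it for several characters at once,
separating them by their Galois actions, as Ohshita does in
\cite{Oh} \S 5.2 for a character and its dual.

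\begin{rem}
We prove nothing for $p\ne3$. We use that the permutation module of
$\mathfrak{S}_3$ over $\F_3$ has only one constituent besides its top
and its socle, and that this constituent is a non-trivial character
whose Selmer groups we can compute.
\end{rem}

The article is organized as follows. In \S\ref{secbase}, we study
Selmer groups and units of $k$. In \S\ref{secconst}, we carry out the
steps (I) and (II). In \S\ref{seckey}, we prove the proposition on
which (III) rests, and in \S\ref{secpf}, we deduce
Theorem~\ref{thmmain}. In \S\ref{secquad}, we prove
Corollary~\ref{cormain}.

\subsection*{Notation}
The absolute Galois group of a field $F$ is denoted by $G_F$. We
write $\omega$ for the mod $3$ cyclotomic character, and identify
$\mu_3$ with $\F(\omega)$ by fixing a primitive cube root of unity.
Whenever we choose a prime of a number field, we also choose a place
of $\overline{\Q}$ above it, and decomposition groups and Frobenius
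elements refer to this place.

All cochains and characters are continuous. For a $1$-cochain $C$, we
have $\delta C(\sigma,\tau)=\sigma C(\tau)-C(\sigma\tau)+C(\sigma)$.
If $\eta$ is a homomorphism to $\F$, we put
$(C\cup\eta)(\sigma,\tau):=\eta(\tau)C(\sigma)$.

\section{Selmer groups and units of the base field}\label{secbase}

We fix $r$ and $d=r-2$ as in Theorem~\ref{thmmain}. In
\S\ref{sssel}, we introduce the base field and four Selmer groups.
In \S\ref{ssev}, we recall the form of global duality which we use,
and in \S\ref{ssunits}, we study the units in the anticyclotomic
tower.

\subsection{Selmer groups}\label{sssel}

We put $k_0:=\Q(\sqrt{-1})$. Let $k^+$ be the layer of degree $r$ of
the cyclotomic $\Z_3$-extension of $\Q$, and put $k:=k^+k_0$. We
denote by $c$ the complex conjugation. The field $k$ has a unique
prime $\p$ above $3$. Since $k/k_0$ is a Galois $3$-extension
ramified at one prime, the class number $h$ of $k$ is prime to $3$
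(\cite{Was} Theorem 10.4).

Let $\beta$ be a square root of $1+\sqrt{-1}$, and $\eps$ the
quadratic character of $k_0(\beta)/k_0$. We put
\[
\Psi:=\{1,\ \omega,\ \eps,\ \omega\eps\}.
\]
As $1+\sqrt{-1}$ is not a square modulo $3$, the character $\eps$ is
unramified and non-trivial at $3$. Hence $\omega$, $\eps$ and
$\omega\eps$ are all non-trivial on the decomposition group at $\p$.
The product $\eps\eps^c$ is the character of $k_0(\sqrt2)/k_0$, so
\begin{equation}\label{eqconj}
\eps^c\notin\Psi\quad\text{and}\quad\omega\eps^c\notin\Psi .
\end{equation}

\begin{dfn}
Let $\psi\in\Psi$, and let $T$ be a finite set of primes of $k$ not
dividing $6$. We denote by $\Sel^T(\psi)$ the group of classes in
$H^1(k,\F(\psi))$ unramified outside $T\cup\{\p\}$, and by
$\Sel^T_\p(\psi)$ its subgroup of classes which are trivial at $\p$.
We omit $T$ if it is empty.
\end{dfn}

\begin{lem}\label{lemsel}
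For every $\psi\in\Psi$, we have $\Sel_\p(\psi)=0$. The dimension of
$\Sel(\psi)$ is $r+1$ if $\psi=1$, and $r$ otherwise.
\end{lem}

\begin{proof}
We have $\Sel_\p(1)=0$ since $3\nmid h$. Let $\psi\ne1$. If
$\Sel_\p(\psi)\ne0$, it contains a non-zero class fixed by the
$3$-group $\Gal(k/k_0)$. Since $\F(\psi)$ has no invariants over $k$
or over $k_\p$, this class comes from a class over $k_0$ which is
unramified outside $3$ and trivial at $3$. We show that there is no
such class.

For $\psi=\omega$, the classes over $k_0$ unramified outside $3$ are
generated by the Kummer class of $3$, which is not a local cube.

The minimal polynomial $T^4-2T^2+2$ of $\beta$ has discriminant
$512$, so the Minkowski bound of $k_0(\beta)$ is less than $4$. The
prime above $2$ is $(\beta)$, and $3$ is inert. Thus $k_0(\beta)$ has
class number one, which settles the case $\psi=\eps$.

For $\psi=\omega\eps$, restriction embeds the classes unramified
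outside $3$ in the two-dimensional space
$\OO_{k_0(\beta)}[1/3]^\times\otimes\F$. It suffices to show that
this space injects into the local multiplicative group modulo cubes,
and hence to show that the unit $u:=1+\beta$ is not a cube at $3$. If
it were, it would be congruent modulo $9$ to a root of unity of order
prime to $3$. Applying the Frobenius automorphism over $k_0$, we would
get $u^9\equiv1-\beta \pmod 9$. However, we have
\[
u^3=(4+3\sqrt{-1})+(4+\sqrt{-1})\beta,
\]
and the coefficient of $1$ in $u^9$, in the basis $1,\beta$ over
$k_0$, is congruent to $4+6\sqrt{-1}$ modulo $9$. This proves the
first assertion.

The group $\Sel(\omega)=\OO_k[1/3]^\times\otimes\F$ has dimension $r$
by Dirichlet's theorem. Let $\psi\ne\omega$, and consider the Galois
group of the maximal extension of $k$ unramified outside $\p$ and the
ramified primes of $\psi$. At each of these primes the character
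$\omega\psi$ is non-trivial, so the local $H^2$ of $\F(\psi)$
vanishes. Since $\Sel_\p(\omega\psi)=0$, the global $H^2$ vanishes by
Poitou--Tate duality. The global Euler characteristic formula now
gives the dimensions. (See \cite{NSW} Chapter VIII.)
\end{proof}

Let $\Gamma_k$ be the Galois group of the maximal abelian pro-$3$
extension of $k$ unramified outside $3$, and
$\Gamma_k=\Gamma^+\times\Gamma^-$ its decomposition under $c$. By
class field theory, the ranks of $\Gamma^+$ and $\Gamma^-$ are at
least $1$ and $r$. By Lemma~\ref{lemsel}, the group $\Gamma_k$ has
$r+1$ generators. Hence $\Gamma^+\simeq\Z_3$ and
$\Gamma^-\simeq\Z_3^r$. We fix a non-zero character
$\psi_{\mathrm{cyc}}\colon\Gamma_k\to\F$ trivial on $\Gamma^-$. Note
that the Frobenius element of a prime $\q\ne\p$ with $\q^c=\q$ lies
in $\Gamma^+$.

\subsection{Evaluation maps}\label{ssev}

We put $M:=k(\mu_3,\beta,\beta^c)$. This is a Galois $2$-extension of
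$k^+$. We call a prime $\q\nmid6$ of $k$ \emph{admissible} if it
splits completely in $M$. Let $\q$ be admissible, and let
$v\in H^1(k,\F(\psi))$ be unramified at $\q$, where $\psi\in\Psi$. We
denote by $v(\q)=\ev_\q(v)\in\F$ the value of $v$ at the Frobenius
element of $\q$.

\begin{lem}\label{lemPT}
Let $T$ be a finite set of admissible primes, and $\psi\in\Psi$.
\begin{enumerate}[{\rm (i)}]
\item For each $\q\in T$, some class in $\Sel^{\{\q\}}(\psi)$ is
ramified at $\q$.
\item The dimension of $\Sel^T_\p(\psi)$ equals the dimension of the
space of linear relations among the forms $\ev_\q$ $(\q\in T)$ on
$\Sel(\omega\psi)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $H^1_s(\q)$ be the quotient of $H^1(k_\q,\F(\psi))$ by the
unramified classes. It has dimension one. Global duality (\cite{Ru}
Theorem 1.7.3) gives exact sequences
\begin{gather*}
\Sel^T(\psi)\to\bigoplus_{\q\in T}H^1_s(\q)
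\to\Sel_\p(\omega\psi)^\vee,\\
0\to\Sel_\p(\psi)\to\Sel^T_\p(\psi)\to\bigoplus_{\q\in T}H^1_s(\q)
\to\Sel(\omega\psi)^\vee,
\end{gather*}
in which a generator of $H^1_s(\q)$ is sent to $\pm\ev_\q$. We
conclude by Lemma~\ref{lemsel}.
\end{proof}

\subsection{Units in the anticyclotomic tower}\label{ssunits}

Let $k^-$ be the fixed field of $\Gamma^+$, so that
$\Gal(k^-/k)=\Gamma^-$. We put $\Omega:=\F[[\Gamma^-]]$. For a finite
subextension $F$ of $k^-/k$, we put $\Omega_F:=\F[\Gal(F/k)]$ and
$E(F):=\OO_F[1/3]^\times\otimes\F$. Let $E_\infty$ be the inverse
limit of the $E(F)$ under the norm maps.

\begin{lem}\label{lemunits}
Each such $F$ has only one prime above $3$, and the class number of
$\OO_F[1/3]$ is prime to $3$. The $\Omega$-module $E_\infty$ is free
of rank $r$, and $E_\infty\otimes_\Omega\Omega_F\simeq E(F)$.
\end{lem}

\begin{proof}
Since $\Sel_\p(1)=0$, the prime $\p$ does not decompose in the
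maximal pro-$3$ extension of $k$ unramified outside $3$. This gives
the first assertion. It follows that $E(F)$ is the group of classes
in $H^1(F,\mu_3)$ unramified outside $3$. As
$\mu_3\not\subset k^-$, we obtain $E(F')^{\Gal(F'/F)}=E(F)$ for
$F\subseteq F'$. In particular the socle of $E(F)$ is $E(k)$, of
dimension $r$, so $E(F)$ embeds in the injective module $\Omega_F^r$.
Both have dimension $r[F:k]$, so $E(F)$ is free of rank $r$. On a
free module, the norm identifies coinvariants with invariants, and
the remaining assertions follow.
\end{proof}

Let $\q$ be an admissible prime, and $\phi\in\Gamma^-$ its Frobenius
element in $k^-/k$. Let $\ell_\q$ be the cubic residue symbol, with
values in $\F$, at the chosen prime of $F$ above $\q$. On elements
prime to $\q$, it is the value of the Kummer class at the Frobenius
element of that prime. The map
\begin{equation}\label{eqres}
(\OO_F/\q\OO_F)^\times\otimes\F\longrightarrow\Omega_F/(\phi-1);\quad
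u\longmapsto\sum_{\sigma\in\Gal(F/k)/\langle\phi\rangle}
\ell_\q(\sigma^{-1}u)\,\sigma
\end{equation}
is an isomorphism of $\Omega_F$-modules, compatible with norms. In
the limit, we obtain a map $E_\infty\to\Omega/(\phi-1)$. We fix a
lift
\[
\rho_\q\in\Hom_\Omega(E_\infty,\Omega)
\]
of this map. Its reduction modulo the maximal ideal of $\Omega$ is
the form $\ev_\q$ on $E(k)=\Sel(\omega)$.

\section{Construction of the field $K$}\label{secconst}

We fix $g$ as in Theorem~\ref{thmmain}. In \S\ref{sscheb}, we prove
two forms of the Chebotarev argument. In \S\ref{ssprimes}, we choose
the ramified primes. The cocycle $z$ is constructed in
\S\ref{sscocycle}, and the field $K$ in \S\ref{sscubic}.

\subsection{Application of the Chebotarev density theorem}
\label{sscheb}

\begin{lem}\label{lemsplit}
Let $F\subseteq F'$ be finite subextensions of $k^-/k$, and
$\gamma\in\Gal(F'/F)$. For each $\psi\in\Psi\setminus\{1\}$, let
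$\lambda_\psi$ be a linear form on a finite subspace $V_\psi$ of
$H^1(F,\F(\psi))$. Then there are infinitely many admissible primes
$\q$ of degree one whose Frobenius element restricts to $\gamma$ on
$F'$ and induces $\lambda_\psi$ on each $V_\psi$.
\end{lem}

\begin{proof}
Since $[FM:F]$ is prime to $3$, restriction embeds $V_\psi$ in the
$\psi$-eigenspace of $\Hom(G_{FM},\F)$ under $\Gal(FM/F)$. These
eigenspaces are independent. Hence the Galois group of the extension
of $FM$ cut out by all the $V_\psi$ is dual to
$\bigoplus_\psi V_\psi$. This extension is linearly disjoint from
$F'M$, because $\Gal(FM/F)$ acts trivially on $\Gal(F'M/FM)$. So some
element of $G_{FM}$ has the required properties, and we apply the
Chebotarev density theorem.
\end{proof}

\begin{lem}\label{leminert}
For each $\psi\in\Psi$, let $\lambda_\psi$ be a linear form on a
finite subspace $V_\psi$ of $H^1(k,\F(\psi))$. Assume that
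$V_\omega=\Sel(\omega)$, and that no non-zero $v\in V_1$ satisfies
$v^c=-v$. Then there are infinitely many admissible primes $\q$ such
that $\ev_\q=\lambda_\psi$ on each $V_\psi$, and such that the prime
of $k^+$ below $\q$ is inert in $k$ and has norm congruent to $1$
modulo $3$.
\end{lem}

\begin{proof}
Let $M'/M$ be the extension cut out by the $V_\psi$ and their
conjugates over $k^+$. It is Galois over $k^+$, and $A:=\Gal(M'/M)$
is an elementary abelian $3$-group. The fields $k(\beta,\beta^c)$ and
$k^+(\mu_3)$ are Galois and linearly disjoint over $k^+$. Hence there
is an involution in $\Gal(M/k^+)$ which is the complex conjugation on
the first and is trivial on the second. We lift it to an involution
$\tau\in\Gal(M'/k^+)$.

The map $1+\tau\colon\bigoplus_\psi V_\psi\to\Hom(A,\F)$ is
injective. Indeed, by (\ref{eqconj}), we may check this on each
summand, and it is clear for $\eps$ and $\omega\eps$. For $\psi=1$ it
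is our assumption. The classes in $\Sel(\omega)$ come from $3$-units
of $k^+$, so $\tau$ acts on them by $\omega(\tau)=1$.

Thus there is $a\in A$ with $(v+\tau v)(a)=\lambda_\psi(v)$ for all
$\psi$ and all $v\in V_\psi$. The left hand side is $v((\tau a)^2)$.
Any prime of $k^+$ with Frobenius element $\tau a$ gives a prime $\q$
as desired.
\end{proof}

\subsection{Choice of the primes}\label{ssprimes}

Let $\mathfrak{n}$ be the maximal ideal of $\F[[y_1,\dots,y_d]]$, and
$J$ the ideal generated by the partial derivatives of $g$. We fix
$N\ge1$ with $\mathfrak{n}^{3^N}\subseteq\mathfrak{n}J^2$. We shall
choose distinct admissible primes $\q_0,\dots,\q_r$. We write $\phi_i$
for a Frobenius element of $\q_i$ and for its images in $\Gamma_k$
and $\Gamma^-$, and we put $\rho_i:=\rho_{\q_i}$. First we fix bases
of the duals of $\Sel(\omega)$, $\Sel(\eps)$ and $\Sel(\omega\eps)$.
Throughout the construction, we require the following.
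\begin{itemize}
\item[(P1)] On $\Sel(\omega)$, the forms
$\ev_{\q_0},\dots,\ev_{\q_{r-1}}$ are the fixed basis of the dual. On
$\Sel(\eps)$ and on $\Sel(\omega\eps)$, so are
$\ev_{\q_1},\dots,\ev_{\q_r}$.
\end{itemize}

\subsubsection*{The prime $\q_0$}
By Lemma~\ref{lemsplit} with $F=k$, we choose $\q_0$ of degree one
such that $\phi_0$ is not a cube in $\Gamma^-$, and $\ev_{\q_0}$
vanishes on $\Sel(\omega\eps)$. By Lemma~\ref{lemPT} (ii), there is a
non-zero class $\kappa\in\Sel^{\{\q_0\}}_\p(\eps)$. It is ramified at
$\q_0$ by Lemma~\ref{lemsel}.

\subsubsection*{The primes $\q_1,\dots,\q_{r-1}$}
We choose $\q_{r-1},\q_1,\q_2,\dots,\q_d$, in this order, by
Lemma~\ref{leminert} with $V_\eps=\Sel(\eps)\oplus\F\kappa$. Once
$\q_j$ is chosen for $j\in\{0,1,r-1\}$, we fix a character
$\psi_j\in\Sel^{\{\q_j\}}(1)$ ramified at $\q_j$. We require the
following.
\begin{itemize}
\item[(P2)] We have $\psi_{\mathrm{cyc}}(\q_{r-1})\ne0$, and
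$\psi_{\mathrm{cyc}}(\q_i)=0$ for $1\le i\le d$. In other words,
$\phi_{r-1}$ generates $\Gamma^+$, and $\phi_1,\dots,\phi_d$ are
cubes in $\Gamma^+$.
\item[(P3)] We have $\kappa(\q_1)\ne0$, and $\kappa(\q_i)=0$ for
$2\le i\le d$.
\item[(P4)] The values of $(\psi_0,\psi_1,\psi_{r-1})$ at
$\q_2,\q_3,\q_4,\q_5$ are $(1,0,0)$, $(0,1,0)$, $(0,0,1)$, $(0,0,0)$
respectively.
\end{itemize}
Note that $d\ge7$. Let us check the hypothesis of
Lemma~\ref{leminert} for the space $V_1$ with basis
$\psi_{\mathrm{cyc}},\psi_0,\psi_1,\psi_{r-1}$. Let $v\in V_1$ satisfy
$v^c=-v$. Since $v$ is unramified at $\q_0^c\ne\q_0$, it is unramified
at $\q_0$. For $j\in\{1,r-1\}$, the conjugation $c$ acts trivially on
$(\OO_k/\q_j)^\times\otimes\F$ by the condition on the norm, so $v$ is
unramified at $\q_j$. Hence $v\in\F\psi_{\mathrm{cyc}}$, and $v=0$.

\subsubsection*{The prime $\q_r$}
We complete $\phi_0$ to a basis
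$\phi_0,\gamma_1,\dots,\gamma_d,\gamma$ of $\Gamma^-$, and put
$x:=\phi_0-1$ and $y_i:=\gamma_i-1$ in $\Omega$. Let $F'$ be the
fixed field of $(\Gamma^-)^{3^N}$ in $k^-$, and $F$ the fixed field
of $\gamma$ in $F'$. We put
\[
\rho:=-(x+g)\rho_0-\sum_{i=1}^d y_i\rho_i-\rho_{r-1}.
\]
For $0\le i\le d$, let $\pi_i\in k$ be a generator of $\q_i^h$. By
considering valuations, we see that the $\pi_i$ are independent
modulo $E(F)$ in $F^\times\otimes\F$. We define a linear form
$\lambda_\omega$ on $V_\omega:=E(F)\oplus\bigoplus_i\F\pi_i$ as
follows. For $u\in E(F)$, the value $\lambda_\omega(u)$ is the
coefficient of the identity in $\rho(u)\in\Omega_F$, and
$\lambda_\omega(\pi_i):=1-\ell_{\q_{r-1}}(\pi_i)$.

The groups $\Sel(\eps)$ and $\Sel(\omega\eps)$ restrict injectively
to $F$. So Lemma~\ref{lemsplit} gives infinitely many primes $\q_r$
which satisfy (P1), have Frobenius element $\gamma$ on $F'$, and
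induce $\lambda_\omega$. We fix one of them. It splits completely in
$F$, and by (\ref{eqres}) we have the following.
\begin{itemize}
\item[(P5)] The maps $\rho_r$ and $\rho$ induce the same map
$E(F)\to\Omega_F$. For $0\le i\le d$, we have
$\ell_{\q_{r-1}}(\pi_i)+\ell_{\q_r}(\pi_i)=1$.
\end{itemize}
We put $S:=\{\q_0,\dots,\q_r\}$. By (P1) and Lemma~\ref{lemPT} (ii),
we have
\begin{equation}\label{eqstrict}
\dim\Sel^S_\p(1)=1,\qquad\Sel^S_\p(\eps)=\F\kappa .
\end{equation}

\subsection{The ring $R$ and the cocycle $z$}\label{sscocycle}

Let $\Gamma_*$ be the quotient of $\Gamma^-$ by the closed subgroup
generated by $\phi_r$. It is also the quotient of $\Gamma_k$ by
$\phi_{r-1}$ and $\phi_r$, and all of $\phi_1,\dots,\phi_r$ are
trivial in it. Since $\phi_r\equiv\gamma$ modulo $3^N$-th powers, we
have $\F[[\Gamma_*]]=\F[[x,y_1,\dots,y_d]]$. We denote its maximal
ideal by $\m$.

By (P1), the elements $\rho_0,\dots,\rho_{r-1}$ form a basis of
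$\Hom_\Omega(E_\infty,\Omega)$. So there is a unique relation
$\sum_{i=0}^ra_i\rho_i=0$ with $a_i\in\Omega$ and $a_r=1$. By (P5),
in $\F[[\Gamma_*]]$ we have
\begin{equation}\label{eqai}
a_0\equiv x+g,\qquad a_i\equiv y_i\ \ (1\le i\le d),\qquad
a_{r-1}\equiv1\pmod{\m^{3^N}}.
\end{equation}

\begin{dfn}
We put $R:=\F[[\Gamma_*]]/(xa_0)$, and let $G_k$ act on it through
$\Gamma_*$. We denote by $\aug\colon R\to\F$ the augmentation.
\end{dfn}

\begin{lem}\label{lemR}
The ring $R$ is isomorphic to $\F[[x,y_1,\dots,y_d]]/(x(x+g))$.
\end{lem}

\begin{proof}
By the Weierstrass preparation theorem, $a_0$ is a unit multiple of
$x+g'$ with $g'\in\mathfrak{n}$. Substituting $x=-g'$ in
(\ref{eqai}), we find
$g'-g\in\mathfrak{n}^{3^N}\subseteq\mathfrak{n}J^2$. By Samuel's
theorem \cite{Sa}, this congruence implies that an automorphism of
$\F[[y_1,\dots,y_d]]$ carries $g'$ to $g$. (For a non-degenerate
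quadratic form $g$, this is the formal Morse lemma.)
\end{proof}

Let $\mathcal{N}$ be the maximal pro-$3$ extension of $k(\beta)$
which is unramified outside $3$ and $S$, and in which the primes above
$S$ have ramification index at most $3$. We put
$\G:=\Gal(\mathcal{N}/k)$, and denote by $D\subseteq\G$ the
decomposition group at $\p$.

\begin{prop}\label{propz}
There are a cocycle $z\colon\G\to R$ vanishing on $D$, and generators
$t_i$ of the inertia groups at $\q_i$, such that $z(t_i)=a_i$ for
$0\le i\le r$. The character $\eta:=\aug\circ z$ has the following
properties.
\begin{enumerate}[{\rm (i)}]
\item It spans $\Sel^S_\p(1)$, and $\eta(t_{r-1})=\eta(t_r)=1$.
\item For $0\le i\le d$, we have $\eta(t_i)=0$ and $\eta(\q_i)\ne0$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $L$ be the maximal abelian extension of $k^-$ of exponent $3$
which is unramified outside $S$ and split completely above $3$. We
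put $Y:=\Gal(L/k^-)$. By class field theory, Lemma~\ref{lemunits} and
(\ref{eqres}), the module $Y$ is the cokernel of
\[
(\rho_i)_i\colon E_\infty\longrightarrow
\bigoplus_{i=0}^r\Omega/(\phi_i-1),
\]
and the $i$-th standard generator is the image of a generator $t_i$
of the inertia group at $\q_i$. We have $(\phi_i-1)a_i=0$ in $R$ for
every $i$. Hence $t_i\mapsto a_i$ defines an $\Omega$-linear map
$Y\to R$. The decomposition group at $\p$ in $\Gal(L/k)$ maps
isomorphically to $\Gamma^-$, so it gives a decomposition
$\Gal(L/k)=Y\rtimes\Gamma^-$. We define $z$ to be the projection to
$Y$ followed by $Y\to R$.

The values $\eta(t_i)$ are given by (\ref{eqai}), and (i) follows
from (\ref{eqstrict}). We regard $\eta$ as an id\`ele class
character. Its restrictions to the local units at $\q_{r-1}$ and
$\q_r$ are $b\ell_{\q_{r-1}}$ and $b'\ell_{\q_r}$ with $b,b'\ne0$.
Their sum vanishes on $E(k)$, where
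$\ell_{\q_r}=-\ell_{\q_{r-1}}\ne0$. So $b=b'$. The product formula
for $\pi_i$ and (P5) now give $h\,\eta(\q_i)=\pm b\ne0$ for
$0\le i\le d$.
\end{proof}

\subsection{The cubic extension}\label{sscubic}

By Lemma~\ref{lemPT} (i), there is a class $\chi\in\Sel^S(\eps)$
ramified at every prime of $S$. The character $\eps$ is locally
trivial at these primes. By (P1), after adding an element of
$\Sel(\eps)$ to $\chi$, we may assume that $\chi$ and $\eta$ are
linearly independent in $H^1(k_{\q_i},\F)$ for $i=r-1$ and $i=r$.

A cocycle representing $\chi$ defines an action
$b\mapsto\eps(\sigma)b+\chi(\sigma)$ of $\G$ on the set $\F$. This
gives a surjection $\G\to\mathfrak{S}_3$ with sign character $\eps$.

\begin{dfn}
Let $U\subseteq\G$ be the stabilizer of $0$, and $K$ its fixed field.
\end{dfn}

The field $K$ is a non-normal cubic extension of $k$, totally
ramified at $S$. Since there are infinitely many choices of $\q_r$,
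we obtain infinitely many fields $K$ of degree $6r$. Every pro-$3$
extension of $K$ unramified outside $3$ lies in $\mathcal{N}$. So
$\Gamma:=\Gal(\Kt/K)$ is a quotient of $U$. It maps onto $\Gamma_*$.

\begin{lem}\label{lemK}
\begin{enumerate}[{\rm (i)}]
\item The group $D$ acts transitively on $\G/U$.
\item For $0\le i\le r$, the element $t_i$ has order $3$ and acts on
$\G/U$ as a $3$-cycle. We can choose the Frobenius element
$\phi_i\in\G$ so that it acts trivially on $\G/U$. It then commutes
with $t_i$, and $\eta(\phi_i)\ne0$.
\item Every character $\theta\colon\Gamma\to\F$ satisfies
$\theta(\phi_i)=0$ for $1\le i\le d$.
\end{enumerate}
\end{lem}

\begin{proof}
The class $\chi$ is ramified at $\q_1$, and $\kappa$ is not. So $\chi$
is non-trivial at $\p$ by (\ref{eqstrict}). This means that $D$ has
no fixed point on $\G/U$, which proves (i).

The decomposition group at $\q_i$ acts by translations, and
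$\chi(t_i)\ne0$. Multiplying $\phi_i$ by a power of $t_i$, we arrange
that $\chi(\phi_i)=0$. The two elements commute because the norm of
$\q_i$ is $1$ modulo $3$. We have $\eta(\phi_i)\ne0$ by
Proposition~\ref{propz} (ii) if $i\le d$, and by the independence of
$\chi$ and $\eta$ otherwise. This proves (ii).

For (iii), we use the transfer $\Gamma_k\to\Gamma$, as in Gras's
theory of $p$-ramification \cite{Gra}. Let $\mathfrak{Q}_i$ be the
prime of $K$ above $\q_i$, whose Frobenius element is $\phi_i\in U$.
Since $\q_i\OO_K=\mathfrak{Q}_i^3$, the transfer sends
$\phi_i\in\Gamma_k$ to $\phi_i^3\in\Gamma$. Let $1\le i\le d$. By
(P2), we have $\phi_i=\phi_{r-1}^{3b}$ in $\Gamma_k$ for some
$b\in\Z_3$. As $\Gamma$ is torsion free, the same relation holds in
$\Gamma$.
\end{proof}

From now on, the $\phi_i$ are chosen as in Lemma~\ref{lemK} (ii).

\section{Obstructions to lifting the cocycle}\label{seckey}

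Let
\begin{equation}\label{eqB}
0\longrightarrow\F\longrightarrow B\longrightarrow R\longrightarrow0
\end{equation}
be an exact sequence of compact $\Z_3[[\Gamma_*]]$-modules. We choose
a continuous section $s\colon R\to B$ of sets with $s(0)=0$, and put
$\xi:=\delta(s\circ z)$. This is a $2$-cocycle of $\G$ with values in
$\F$, vanishing on $D\times D$. The goal of this section is the
following proposition.

\begin{prop}\label{propkey}
\begin{enumerate}[{\rm (i)}]
\item Let $\theta\colon\Gamma\to\F$ be a character. Suppose that a
cochain $f\colon U\to\F$ vanishes on $D\cap U$ and satisfies
$\delta f=\theta\cup\eta+\xi$ on $U\times U$. Then $\theta$ factors
through $\Gamma_*$, and the sequence {\rm (\ref{eqB})} splits.
\item Every character $U\to\F$ vanishing on $D\cap U$ is a multiple
of $\eta$.
\end{enumerate}
\end{prop}

In \S\ref{ssshap}, we turn the hypothesis into an equation on $\G$
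with values in a permutation module. In \S\ref{sspfkey}, we solve it
along the composition series of that module.

\subsection{Passage to the base field}\label{ssshap}

Let $P$ be the $\G$-module of functions $\G/U\to\F$. We identify $\F$
with the submodule of constant functions. Let $\Sigma\colon P\to\F$
be the sum of the values, and $P^0$ its kernel. Then
$\F\subset P^0\subset P$ and $P^0/\F\simeq\F(\eps)$. For each $i$, we
have
\begin{equation}\label{eqP}
(1+t_i+t_i^2)b=\Sigma b\quad(b\in P),\qquad
P^{t_i}=(t_i-1)P^0=\F .
\end{equation}

Let $H^*(\G,D;P)$ be the cohomology of the kernel of the surjective
restriction map $C^*(\G,P)\to C^*(D,P)$, and define
$H^*(U,D\cap U;\F)$ in the same way. Restriction to $U$, followed by
evaluation at the trivial coset, gives a map
\begin{equation}\label{eqshap}
H^*(\G,D;P)\longrightarrow H^*(U,D\cap U;\F).
\end{equation}
By Lemma~\ref{lemK} (i), Shapiro's lemma applies both to $\G$ and to
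$D$. Hence (\ref{eqshap}) is an isomorphism by the five lemma. In
degree one, these groups consist of the cocycles vanishing on $D$ and
on $D\cap U$ respectively.

Suppose that we are in the situation of Proposition~\ref{propkey} (i).
Let $\Theta\colon\G\to P$ be a cocycle corresponding to $\theta$ under
Shapiro's lemma. By (\ref{eqshap}) in degree two, there is a cochain
$C\colon\G\to P$ vanishing on $D$ such that
\begin{equation}\label{eqmain}
\delta C=\Theta\cup\eta+\xi .
\end{equation}
For any $b\in P$, all these properties are preserved by the
substitution
\begin{equation}\label{eqsubst}
\Theta(\sigma)\mapsto\Theta(\sigma)-(\sigma-1)b,\qquad
C(\sigma)\mapsto C(\sigma)-\eta(\sigma)b .
\end{equation}

\begin{lem}\label{lemlocal}
Any such pair $(\Theta,C)$ satisfies the following.
\begin{enumerate}[{\rm (i)}]
\item For $0\le i\le r$, we have $\Theta(t_i)\in P^0$ and
$\Theta(\phi_i)\in\F$.
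\item For $1\le i\le d$, we have $\Sigma C(t_i)=0$.
\item For $1\le i\le r$, we have
\[
(t_i-1)C(\phi_i)=\eta(\phi_i)\Theta(t_i)-\eta(t_i)\Theta(\phi_i).
\]
For $i=0$, this holds modulo $\F$.
\end{enumerate}
\end{lem}

\begin{proof}
We drop the index $i$. The relations $t^3=1$ and $t\phi=\phi t$ give
$(1+t+t^2)\Theta(t)=0$ and
$(t-1)\Theta(\phi)=(\phi-1)\Theta(t)=0$. So (i) follows from
(\ref{eqP}).

For (ii), we sum (\ref{eqmain}) over the pairs $(t^j,t)$ with
$j=0,1,2$. Since $\eta(t)=0$ and $t$ acts trivially on $B$, we obtain
$\Sigma C(t)=3s(a_i)$. Multiplication by $3$ on $B$ induces a
homomorphism of modules $R\to\F$, which kills the maximal ideal of
$R$. Hence $3s(a_i)=0$.

For (iii), we subtract the values of (\ref{eqmain}) at $(t,\phi)$ and
$(\phi,t)$. The term $\xi(t,\phi)-\xi(\phi,t)$ lies in $\F$. It
vanishes for $i\ge1$, since $t$ and $\phi$ then act trivially on $B$.
\end{proof}

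We need one more identity. Let $\zeta\colon\Gamma_*\to\F$ be a
character. Since $xa_0\in\m^2$, there is a linear form
$\partial_\zeta\colon R\to\F$ which kills $1$ and $\m^2$, and sends
$\sigma-1$ to $\zeta(\sigma)$ for every $\sigma\in\Gamma_*$. It
satisfies
$\partial_\zeta(\sigma b)=\partial_\zeta(b)+\zeta(\sigma)\aug(b)$.
Hence
\begin{equation}\label{eqder}
\delta(\partial_\zeta\circ z)=-\zeta\cup\eta .
\end{equation}

\subsection{Proof of Proposition \ref{propkey}}\label{sspfkey}

\begin{proof}
Let $(\Theta,C)$ be as in (\ref{eqmain}).

\emph{Step 1: we may assume that $\Theta$ and $C$ take values in
$P^0$.}
The character $\zeta:=\Sigma\Theta$ of $\G$ kills all $t_i$ and
$\phi_i$ by Lemma~\ref{lemlocal} (i). So it factors through
$\Gamma_*$, and $\zeta(\phi_0)=0$. Since $\Sigma$ kills $\F$, we have
$\delta(\Sigma C)=\zeta\cup\eta$. By (\ref{eqder}), the function
$\Sigma C+\partial_\zeta\circ z$ is a character of $\G$ vanishing on
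$D$. By Proposition~\ref{propz} (i), it equals $u\eta$ for some
$u\in\F$. We evaluate it at $t_i$ for $1\le i\le d$. By
Lemma~\ref{lemlocal} (ii) and (\ref{eqai}), we obtain
\[
0=\partial_\zeta(a_i)=\zeta(\gamma_i).
\]
Thus $\zeta=0$ and $\Sigma C=u\eta$. We apply (\ref{eqsubst}) with an
element $b$ satisfying $\Sigma b=u$.

\emph{Step 2: we may assume moreover that $\Theta$ takes values in
$\F$.}
Let $\bar\Theta$ and $\bar C$ be the images of $\Theta$ and $C$ in
$P^0/\F\simeq\F(\eps)$. Let $0\le i\le r$. We have
$\bar\Theta(\phi_i)=0$ by Lemma~\ref{lemlocal} (i). By
Lemma~\ref{lemlocal} (iii) and (\ref{eqP}), we have
$\eta(\phi_i)\bar\Theta(t_i)=0$, and hence $\bar\Theta(t_i)=0$. So the
class of $\bar\Theta$ lies in $\Sel(\eps)$ and is killed by every
$\ev_{\q_i}$. It is zero by (P1). We apply (\ref{eqsubst}) with a
suitable $b\in P^0$.

Now $\Theta$ is a character of $\G$ whose restriction to $U$ is
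$\theta$. The cochain $\bar C$ is a cocycle vanishing on $D$. By
(\ref{eqstrict}), its class is $v\kappa$ for some $v\in\F$.

\emph{Step 3: the character $\Theta$ is unramified at $S$.}
Let $2\le i\le d$. By (P3), we have $C(\phi_i)\in\F$. Since
$\eta(t_i)=0$, Lemma~\ref{lemlocal} (iii) gives $\Theta(t_i)=0$. Hence
we can write
\[
\Theta=w\eta+w_0\psi_0+w_1\psi_1+w_{r-1}\psi_{r-1}+\Theta'
\]
with coefficients in $\F$ and $\Theta'\in\Sel(1)$. At
$\q_2,\dots,\q_5$, the character $\Theta$ vanishes by
Lemma~\ref{lemK} (iii), and $\Theta'$ vanishes by (P2). By (P4),
evaluation at $\q_5$ gives $w=0$. Evaluation at $\q_2,\q_3,\q_4$ then
gives $w_0=w_1=w_{r-1}=0$.

\emph{Step 4: the cochain $C$ takes values in $\F$, and $\Theta$
factors through $\Gamma_*$.}
By Step 3 and Lemma~\ref{lemlocal} (iii), we have
$(t_1-1)C(\phi_1)=0$. So $v\kappa(\q_1)=\bar C(\phi_1)=0$, and $v=0$
by (P3). Thus $\bar C$ is a coboundary vanishing on $D$. As $\eps$ is
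non-trivial on $D$, we have $\bar C=0$. Now
Lemma~\ref{lemlocal} (iii) for $i=r-1$ and $i=r$ gives
$\Theta(\phi_{r-1})=\Theta(\phi_r)=0$. Hence $\Theta$ factors through
$\Gamma_*$, and so does $\theta$.

\emph{Step 5: the sequence {\rm (\ref{eqB})} splits.}
By (\ref{eqmain}) and (\ref{eqder}), the cocycle $\xi$ is the
coboundary of the $\F$-valued cochain $C+\partial_\Theta\circ z$. So
$z$ lifts to a cocycle $\tilde z\colon\G\to B$. The element
$e:=\tilde z(t_r)$ lifts $1\in R$, and $3e=0$ since $t_r^3=1$. We have
$\tilde z(t_0)\in a_0e+\F$. Since $t_0$ and $\phi_0$ commute, we obtain
\[
xa_0e=(\phi_0-1)\tilde z(t_0)=(t_0-1)\tilde z(\phi_0)=0 .
\]
Hence $1\mapsto e$ defines a splitting. This proves (i).

For (ii), let $f\colon U\to\F$ be a character vanishing on $D\cap U$.
By (\ref{eqshap}) in degree one, it comes from a cocycle
$C\colon\G\to P$ vanishing on $D$. Then (\ref{eqmain}) holds with
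$\Theta=0$, $B=\F\oplus R$ and $\xi=0$. We run Steps 1--4. The
substitutions (\ref{eqsubst}) change $f$ only by multiples of $\eta$.
At the end, $C$ takes values in $\F$, and $\Theta$ is a character of
$\G$ trivial on the non-normal subgroup $U$ of index $3$. So
$\Theta=0$, and $C$ is a character of $\G$ vanishing on $D$. It is a
multiple of $\eta$, and therefore so is $f$.
\end{proof}

\section{Proof of Theorem \ref{thmmain}}\label{secpf}

Let $K$ be the field constructed in \S\ref{sscubic}, and let
$K_\infty=\Kt$. In \S\ref{ssmodule}, we determine $X'$. In
\S\ref{ssclass}, we pass to $X$ and to the class numbers.

\subsection{The module $X'$}\label{ssmodule}

\begin{lem}\label{lemone}
The field $\Kt$ has only one prime above $3$.
\end{lem}

\begin{proof}
By Lemma~\ref{lemK} (i), this is true for $K$. It remains to show
that $D\cap U$ maps onto $\Gamma$. Otherwise, some non-zero character
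$\Gamma\to\F$ vanishes on $D\cap U$, and it is $\pm\eta$ by
Proposition~\ref{propkey} (ii). But $\eta(\phi_1)\ne0$, which
contradicts Lemma~\ref{lemK} (iii).
\end{proof}

Let $L'/\Kt$ be the extension with Galois group $X'$. By
Lemma~\ref{lemone}, the image of $D\cap U$ is a complement to $X'$ in
$\Gal(L'/K)$. The projection $X'\rtimes\Gamma\to X'$ gives a
surjective cocycle $z'\colon U\to X'$ vanishing on $D\cap U$.

\begin{prop}\label{propX}
We have $X'\simeq R$ as $\Lambda$-modules.
\end{prop}

\begin{proof}
The restriction of $z$ to $\Gal(\mathcal{N}/\Kt)$ is a
$\Gamma$-equivariant homomorphism, which kills the decomposition
group above $3$. It is unramified elsewhere. Indeed, the inertia
groups of $\G$ above $S$ meet $U$ trivially by Lemma~\ref{lemK} (ii),
and the remaining ones outside $3$ have order at most $2$. So we
obtain a $\Lambda$-linear map $\varpi\colon X'\to R$ with
$\varpi\circ z'=z$ on $U$. It is surjective, because $z(\phi_1)$ is a
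unit of $R$.

Suppose that $\Ker\varpi\ne0$. By Nakayama's lemma, $X'$ has a
quotient $B'$ which is an extension of $R$ by $\F$. We write
$\Gamma=\Gamma_0\times\Gamma_1$, where $\Gamma_0$ is the kernel of
$\Gamma\to\Gamma_*$. The group $\Gamma_0$ acts trivially on $R$ and on
$\F$, and $\Hom_\Lambda(R,\F)=\F\cdot\aug$. Hence there is a character
$\theta$ of $\Gamma_0$ such that $(\sigma-1)b=\theta(\sigma)\aug(b)$
for all $\sigma\in\Gamma_0$ and $b\in B'$. We extend $\theta$ to
$\Gamma$ so that it is trivial on $\Gamma_1$. Let $B$ be the group $B'$
with the action of $\Gamma_1\simeq\Gamma_*$, and choose $s$ and $\xi$
as in \S\ref{seckey}.

We write the image of $z'$ in $B'$ as $s\circ z-f$, where
$f\colon U\to\F$ vanishes on $D\cap U$. The cocycle condition reads
$\delta f=\theta\cup\eta+\xi$. By Proposition~\ref{propkey} (i), we
have $\theta=0$, and $B=B'$ splits. So we may take $s$ to be
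$\Lambda$-linear. Then $\xi=0$, and $f=u\eta$ for some $u\in\F$ by
Proposition~\ref{propkey} (ii). Thus the image of $z'$ in $B'$ lies in
the proper submodule $\{s(b)-u\aug(b)\mid b\in R\}$. This contradicts
the surjectivity of $z'$.
\end{proof}

\subsection{The class numbers}\label{ssclass}

\begin{proof}[Proof of Theorem \ref{thmmain}]
The assertion (i) follows from Proposition~\ref{propX} and
Lemma~\ref{lemR}.

Let $I_n\subseteq\Lambda$ be the ideal generated by the
$\sigma^{3^n}-1$ with $\sigma\in\Gamma$. The inertia group above $3$
has finite index in $\Gamma$. So for large $n$, exactly one prime
ramifies in $\Kt/K_n$, and it is totally ramified. Its inertia group is
then a complement to $X$ in the Galois group over $K_n$ of the maximal
unramified abelian pro-$3$ extension of $\Kt$. It follows that
$X/I_nX$ is the $3$-part of the class group of $K_n$.

We put $Z:=\Ker(X\to X')$. By Lemma~\ref{lemone}, it is topologically
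generated by one Frobenius element, which is fixed by $\Gamma$. Since
$3X'=0$, multiplication by $3$ is a $\Lambda$-linear map $X\to Z$. It
factors through $X/I_0X$, which is finite. Hence $3Z$ is finite, and
so is $Z$. Therefore $X$ has Krull dimension $d$, whereas $\Lambda$ has
dimension at least $3r+2$. This proves (ii).

Since $\bigcap_nI_nX=0$, we have $Z\cap I_nX=0$ for large $n$. If we
put $\#Z=3^\nu$, then $e_n=\dim_\F R/I_nR+\nu$ for large $n$. Let
$q=3^n$. The ideal $I_nR$ is generated by the $q$-th powers of the
elements of the maximal ideal of $R$, so it depends only on the ring
$R$. We put $A_q:=\F[[y_1,\dots,y_d]]/(y_1^q,\dots,y_d^q)$. By
Lemma~\ref{lemR}, we have
\[
R/I_nR\simeq A_q[x]/(x^2+gx,\ x^q).
\]
The ring $A_q[x]/(x^2+gx)$ is free over $A_q$ with basis $1,x$. In
this ring, the element $x^q=g^{q-1}x$ generates the ideal
$g^{q-1}A_qx$. Hence $\dim_\F R/I_nR=2q^d-s_n(g)$, and we obtain
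(iii).
\end{proof}

\section{Splitting numbers of quadrics}\label{secquad}

In this section, we put $g:=y_1^2+\dots+y_d^2$, and compute $s_n(g)$
by the method of Han and Monsky \cite{HM}.

\subsection{The representation ring}

Let $\mathcal{R}$ be the Grothendieck ring, with respect to direct
sums, of finite dimensional $\F[T]$-modules on which $T$ is nilpotent.
Here $T$ acts on a tensor product by $T\otimes1+1\otimes T$. The
classes $\delta_j$ of $\F[T]/(T^j)$ with $j\ge1$ form a basis. We put
$\delta_0:=0$ and $\lambda_j:=(-1)^j(\delta_{j+1}-\delta_j)$, so that
$\lambda_0=1$. The following rules are proved in \cite{HM} \S 3. If
$q=3^n$, $0\le i<q$ and $j\ge1$, then
\begin{equation}\label{eqHM}
\lambda_i\lambda_{qj}=\lambda_{qj+i},\qquad
\lambda_i\lambda_{qj-1}=\lambda_{qj-1-i},\qquad
\lambda_q^2=1+\lambda_{2q-1}+\lambda_{2q}.
\end{equation}
Let $\alpha\colon\mathcal{R}\to\Z$ be the linear form counting Jordan
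blocks. It kills $\lambda_j$ for $j\ge1$. Let $\mathcal{R}_q$ be the
subring spanned by $\delta_1,\dots,\delta_q$. For
$W\in\mathcal{R}_q$, we have $\delta_qW=(\dim W)\delta_q$. We put
$u:=-\lambda_q$ and $w:=\lambda_{q-1}$. By (\ref{eqHM}), for
$0\le j\le q$ we have
\begin{equation}\label{equw}
u\delta_j=\delta_{q+j}-\delta_q,\qquad
w\delta_j=\delta_q-\delta_{q-j}.
\end{equation}

\begin{lem}\label{lemalpha}
Let $W\in\mathcal{R}_q$ satisfy $wW=eW$ with $e=\pm1$. Then for every
polynomial $H$ over $\Z$, we have
\[
\alpha(H(u)W)=
\Bigl(\tfrac12H(0)+\tfrac13H(e)+\tfrac16H(-2e)\Bigr)\alpha(W).
\]
\end{lem}

\begin{proof}
By (\ref{eqHM}), we have $\lambda_{2q-1}=-uw$, and hence
$u^2W=W-euW+\lambda_{2q}W$. We also have
\[
\lambda_q\lambda_{2q}=\lambda_q\lambda_{3q-1}w
=\lambda_{2q-1}w=\lambda_q .
\]
So $u(u-e)(u+2e)W=0$, and it suffices to check the formula for
$H(u)=1,u,u^2$. This follows from
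$\alpha(uW)=\alpha(\lambda_{2q}W)=0$.
\end{proof}

\begin{prop}\label{propquad}
Let $d\ge3$ be odd, and put $l:=(2^{d-1}-1)/3$. Then
\[
s_n(g)=3^{(d-1)n}-2^{d-1}\cdot\frac{3^{(d-1)n}-l^n}{3^{d-1}-l}.
\]
\end{prop}

\begin{proof}
The class of $\F[y]/(y^q)$, with $T$ acting as $y^2$, is
$V_q:=\delta_{(q+1)/2}+\delta_{(q-1)/2}$. So the class of $A_q$, with
$T$ acting as $g$, is $V_q^d$. The number $s_n(g)$ is the coefficient
of $\delta_q$ in $V_q^d$, which equals $\alpha(wV_q^d)$ by
(\ref{equw}).

We put $W_q:=V_q-\delta_q$ and $b_n:=\alpha(W_q^d)$. We have
$\delta_qW_q=0$ and $wW_q=-W_q$. Hence
$V_q^d=q^{d-1}\delta_q+W_q^d$, and
\[
\alpha(V_q^d)=q^{d-1}+b_n,\qquad s_n(g)=q^{d-1}-b_n .
\]
By (\ref{equw}), we have $V_{3q}=(2+u)\delta_q+uW_q$, so that
\[
V_{3q}^d=q^{d-1}(2+u)^d\delta_q+u^dW_q^d .
\]
We apply Lemma~\ref{lemalpha} to the first term with $e=1$, and to
the second with $e=-1$. This gives
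\[
(3q)^{d-1}+b_{n+1}=q^{d-1}(2^{d-1}+3^{d-1})+l\,b_n .
\]
Thus $b_{n+1}=2^{d-1}3^{(d-1)n}+l\,b_n$. Since $b_0=0$, the assertion
follows.
\end{proof}

\subsection{Proof of Corollary \ref{cormain}}

\begin{proof}
The form $g$ has an isolated critical point, and $d=r-2\ge7$ is odd.
So the formula for $e_n$ follows from Theorem~\ref{thmmain} and
Proposition~\ref{propquad}. The integer
$3l=(2^{(d-1)/2}-1)(2^{(d-1)/2}+1)$ is a product of two coprime
factors greater than one. Hence $l$ is not a power of $3$. The
functions $n\mapsto n^ib^n$, for distinct pairs $(i,b)$ with $b>0$,
are linearly independent on every infinite arithmetic progression.
Since $l^n$ occurs in $e_n$ with a non-zero coefficient, $e_n$ does
not agree with a polynomial in $3^n$ and $n$ on any such progression.
\end{proof}

\begin{thebibliography}{NSW}

\bibitem[CM]{CM}
Cuoco, A.\ and Monsky, P.,
\textit{Class numbers in $\Z_p^d$-extensions},
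Math.\ Ann.\ \textbf{255} (1981), 235--258.

\bibitem[DV]{DV}
DuBose, S.\ and Valli\`eres, D.,
\textit{On $\Z_\ell^d$-towers of graphs},
Algebr.\ Comb.\ \textbf{6} (2023), 1331--1346.

\bibitem[Gra]{Gra}
Gras, G.,
\textit{Class field theory: from theory to practice},
Springer, 2003.

\bibitem[Gre]{Gre}
Greenberg, R.,
\textit{Iwasawa theory---past and present},
Adv.\ Stud.\ Pure Math.\ \textbf{30} (2001), 335--385.

\bibitem[HM]{HM}
Han, C.\ and Monsky, P.,
\textit{Some surprising Hilbert--Kunz functions},
Math.\ Z.\ \textbf{214} (1993), 119--135.

\bibitem[Iw]{Iw}
Iwasawa, K.,
\textit{On the $\mu$-invariants of $\Z_\ell$-extensions},
in Number theory, algebraic geometry and commutative algebra,
Kinokuniya, 1973, 1--11.

\bibitem[Mo1]{Mo1}
Monsky, P.,
\textit{The Hilbert--Kunz function},
Math.\ Ann.\ \textbf{263} (1983), 43--49.

\bibitem[Mo2]{Mo2}
Monsky, P.,
\textit{Fine estimates for the growth of $e_n$ in
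$\Z_p^d$-extensions},
Adv.\ Stud.\ Pure Math.\ \textbf{17} (1989), 309--330.

\bibitem[NSW]{NSW}
Neukirch, J., Schmidt, A.\ and Wingberg, K.,
\textit{Cohomology of number fields}, 2nd ed., Springer, 2008.

\bibitem[Oh]{Oh}
Ohshita, T.,
\textit{On higher Fitting ideals of Iwasawa modules of ideal class
groups over imaginary quadratic fields and Euler systems of elliptic
units II}, arXiv preprint, 2017.

\bibitem[Oz]{Oz}
Ozaki, M.,
\textit{Construction of $\Z_p$-extensions with prescribed Iwasawa
modules}, J.\ Math.\ Soc.\ Japan \textbf{56} (2004), 787--801.

\bibitem[Ru]{Ru}
Rubin, K.,
\textit{Euler systems},
Ann.\ of Math.\ Studies \textbf{147}, Princeton Univ.\ Press, 2000.

\bibitem[Sa]{Sa}
Samuel, P.,
\textit{Alg\'ebricit\'e de certains points singuliers
alg\'ebro\"{\i}des},
J.\ Math.\ Pures Appl.\ \textbf{35} (1956), 1--6.

\bibitem[Th]{Th}
Thaine, F.,
\textit{On the ideal class groups of real abelian number fields},
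Ann.\ of Math.\ \textbf{128} (1988), 1--18.

\bibitem[Wan]{Wan}
Wan, D.,
\textit{Class numbers and $p$-ranks in $\Z_p^d$-towers},
J.\ Number Theory \textbf{203} (2019), 139--154.

\bibitem[Was]{Was}
Washington, L.,
\textit{Introduction to cyclotomic fields}, 2nd ed., Springer, 1997.

\end{thebibliography}
\end{document}
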